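\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\E{\mathbb{E}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\title{Centerpoints and point location: Optimal linear decision trees for $k$-SUM and knapsack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study point location among $n$ hyperplanes in $\R^d$. For integer coefficients of absolute value at most $W$, we construct a linear decision tree of depth $O(d\log n+d\log\log W)$. This determines the linear decision tree complexity of three classical problems on $m$ numbers: it is $\Theta(m\log m)$ for $k$-SUM and for sorting $X+Y$, and $\Theta(m^2)$ for knapsack. For arbitrary real coefficients, we give a deterministic tree whose depth is within a factor $O(\log d)$ of the worst-case lower bound.
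\end{abstract}

\section{Introduction}\label{sec:intro}

Let $H$ be a set of $n$ nonzero linear forms on $\R^d$, where $n\ge d\ge2$. The \emph{point location problem} asks for the vector
\begin{equation}\label{eq:problem}
\big(\sign h(x)\big)_{h\in H}\in\{-1,0,1\}^H
\end{equation}
of an unknown point $x\in\R^d$. Our only access to $x$ is an oracle that receives a linear form $q$, not necessarily from $H$, and reports $\sign q(x)$. A deterministic algorithm in this model is a \emph{linear decision tree}, and its worst-case number of queries is its \emph{depth}. Affine forms are handled by appending a coordinate equal to $1$. Many combinatorial problems reduce to~\eqref{eq:problem}. For instance, $k$-SUM asks whether $k$ of $m$ given reals add up to $0$, and knapsack asks whether some subset of them adds up to $1$.

Counting the possible outputs shows that depth $\Omega(d\log(n/d))$ is needed in the worst case. How closely this bound can be approached has been studied for fifty years. The depth of the trees of Dobkin and Lipton~\cite{DL76} is exponential in $d$. Meyer auf der Heide~\cite{MadH} obtained polynomial depth for knapsack, and Meiser~\cite{Meiser} for every $H$. Ezra and Sharir~\cite{ES} reduced the dependence on $d$ to nearly quadratic. Gr{\o}nlund and Pettie~\cite{GP} gave the first subquadratic tree for 3-SUM.

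The best bounds known to us are the following. For integer coefficients bounded by $W$, Kane, Lovett and Moran~\cite{KLM} achieve depth $O(d\log(dW)\log n)$. This is $O(m\log^2m)$ for $k$-SUM and $O(m^2\log m)$ for knapsack, a logarithmic factor above the lower bounds. For real coefficients, Hopkins, Kane, Lovett and Mahajan~\cite{HKLM} give two \emph{randomized} algorithms. One has bounded error and uses $O(d\log^2d\log n)$ queries. The other never errs and uses $d^{1+o(1)}\log n$ queries in expectation.

We close the gap for integer data, and improve both bounds for real data with a deterministic tree. Like most of the works above, we proceed in rounds that each settle a constant fraction of the remaining forms. A single round can require $\Omega(d\log d)$ queries. To do better overall, we charge the queries of all rounds to one measure, by means of medians.

\subsection*{Centerpoints}
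Let $\mu$ be a probability measure supported on a closed set $S$. Basu and Oertel~\cite{BO} call a point of $S$ a \emph{centerpoint} if it maximizes the least measure of a halfspace containing it. They show that this measure is at least the reciprocal of the Helly number of $S$. A cut through a centerpoint therefore removes a fixed fraction of what remains, whatever the oracle answers, and the number of cuts is logarithmic in the initial measure. They use this for convex mixed-integer optimization. The first of our two tools resembles this principle, and the second is a tropical version of it.

\begin{enumerate}
\item \emph{Medians.} The Helly number of $\Z$ is $2$, and centerpoints are medians. We put a counting measure on a finite set of proxies for $x$, project it to $\Z$, and cut at a median. Fredman~\cite{Fredman} sorted in this way when the order is known to lie in a small family, and~\cite{KLM} applies his algorithm within a round. Our proxies are chosen once and serve every search of every round.

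\item \emph{Max-times centerpoints.} A positive vector $p$ divides $\R^d_{\ge0}$ into the $d$ sectors $\{\alpha:\alpha_jp_j=\max_k\alpha_kp_k\}$. The corresponding (tropical) convexity on rays has Helly number $d$; see~\cite{DS,GM}. A centerpoint is a $p$ for which each sector has measure at least $1/d$. For real data this plays the role that radial isotropic position has in~\cite{KLMgen,HKLM}.
\end{enumerate}

\subsection*{Our Results}
In Section~\ref{sec:integer}, we prove the bound $O(d\log n+d\log\log W)$ (Theorem~\ref{thm:integer}). It is optimal up to a constant factor when $n\ge d^{1+\epsilon}$ and the coefficients have $n^{O(1)}$ bits. It also gives tight bounds for $k$-SUM, knapsack and sorting $X+Y$; see Table~\ref{tab:bounds}. Each query combines at most two forms, as in the generalized comparison trees of~\cite{KLMgen}.

In Section~\ref{sec:test}, we show that a round needs to inspect only $O(d)$ forms, chosen without knowledge of $x$. Both of our algorithms depend on this.

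In Section~\ref{sec:real}, we treat arbitrary real coefficients and obtain depth $O(d\log d\,\log(2n/d))$ (Theorem~\ref{thm:real}). We know of no earlier deterministic bound that is subquadratic in $d$. We also show that determining half of the signs takes $\Theta(d\log d)$ queries in the worst case. Whether the factor $\log d$ can be removed for real data is left open.

As usual in this model, only queries are counted. We make no claim about the time needed to construct the trees.

The \emph{localization set} $E$ of a node is the convex cone of inputs that reach it. A form is \emph{settled} at the node if its sign is constant on $E$. In the upper bounds we assume that $H$ contains the coordinate forms, which at most doubles $n$. We use the standard fact that the number of sign vectors of $M\ge d$ linear forms on $\R^d$ is at most
\begin{equation}\label{eq:faces}
\sum_{i=0}^d2^i\binom Mi\le\Big(\frac{2eM}{d}\Big)^d .
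\end{equation}

\section{The connection to point location}\label{sec:integer}

Let $B=\{b_1,\dots,b_d\}$ be a basis of the space of linear forms. For a form $h$, write
\[
h=\sum_{j=1}^dc_{hj}b_j,\qquad m_B(h,x):=\max_j|c_{hj}b_j(x)| .
\]
If there is little cancellation in this sum at $x$, then rough values of the $b_j(x)$ reveal the sign of $h(x)$. This motivates the following notions.

\begin{definition}\label{def:test}
The basis $B$ is \emph{adapted} to $h$ at $x$ if $m_B(h,x)\le2|h(x)|$. A spanning set $R\subseteq H$ is a \emph{test set} for $U\subseteq H$ if the following holds for every $x\in\R^d$: each basis $B\subseteq R$ that is adapted at $x$ to all of $R$ is adapted at $x$ to at least $\frac34|U|$ members of $U$.
\end{definition}

We will see in Lemma~\ref{lem:adapted} that such a basis always exists. Theorem~\ref{thm:test} will show that every $U$ has a test set of size at most $N:=Cd$, where $C$ is an absolute positive integer. For the rest of the paper we put
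\[
\eta:=\frac1{40dN}.
\]

Now let the forms of $H$ have integer coefficients of absolute value at most $W$, where $W\ge4$. Put $\Delta:=(dW)^d$ and $\theta_t:=(1+\eta)^t$, and let $T$ be the least integer with $\theta_T\ge4d\Delta$. Define
\[
H^+:=H\cup\{\theta_th\pm h' : h,h'\in H,\ 0\le t\le T\}.
\]
Let $S\subseteq\R^d$ contain exactly one point for each sign vector of $H^+$ that occurs, and let $\nu$ be the counting measure on $S$.

\begin{definition}[CENTERPOINT SEARCH]\label{def:search}
Let $E$ be the current localization set. Let $\varphi:E\to\Z$ be such that, for every integer $t$, at most one query from $H^+$ decides whether $\varphi(x)\ge t$. The \emph{centerpoint search} for $\varphi(x)$ repeats the following step.
\begin{quote}
{\bf PROBE:} Choose $t\in\Z$ such that $\{y\in E:\varphi(y)<t\}$ and $\{y\in E:\varphi(y)>t\}$ both have measure at most $\nu(E)/2$. Ask whether $\varphi(x)\ge t$ and whether $\varphi(x)\ge t+1$, and update $E$. Stop if $\varphi(x)=t$. Otherwise the probe \emph{fails}.
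\end{quote}
\end{definition}

\begin{definition}[CENTERPOINT TREE]\label{def:tree}
Start with $U:=H$. While $U\neq\emptyset$, choose a test set $R$ for $U$ with $|R|\le N$ and perform the following round.
\begin{quote}
{\bf SIGNS:} Query every $r\in R$.

{\bf ORDER:} Sort the forms $r\in R$ with $r(x)\ne0$ by nondecreasing $|r(x)|$, inserting them one at a time. To insert $r$ into the sorted list $r_1,\dots,r_k$, run a centerpoint search for the number of indices $i$ with $|r_i(x)|\le|r(x)|$.

{\bf RATIOS:} For each consecutive pair $r_i,r_{i+1}$ of the final list, run a centerpoint search for the largest $t\in\{0,\dots,T\}$ with $\theta_t|r_i(x)|\le|r_{i+1}(x)|$.

{\bf UPDATE:} Delete all settled forms from $U$.
\end{quote}
\end{definition}

The signs of the forms in $R$ are known before the searches begin. Each comparison of absolute values is therefore one query from $H^+$, as Definition~\ref{def:search} requires.

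\begin{theorem}[Integer point location bound]\label{thm:integer}
The centerpoint tree solves~\eqref{eq:problem} and has depth
\[
O(d\log n+d\log\log W).
\]
\end{theorem}

\begin{proof}
The progress made in a round is described by the following claim.

\begin{claim}\label{claim:settle}
If a basis $B\subseteq R$ is adapted to $h\in H$ at $x$, then $h$ is settled at the end of the round.
\end{claim}

Granting the claim, Lemma~\ref{lem:adapted} and Definition~\ref{def:test} show that each round deletes at least three quarters of $U$. So there are at most $1+\log_4n$ rounds. A round makes at most $N$ sign queries and $2N$ searches, and only the last probe of a search does not fail.

It remains to count the failed probes. All queries belong to $H^+$. Hence the point of $S$ with the same sign vector as $x$ never leaves $E$, and $\nu(E)\ge1$ throughout. The measure $\nu(E)$ never increases, and a failed probe reduces it by at least half. Thus at most $\log_2|S|$ probes fail \emph{in all rounds together}. In particular every search terminates, and the depth is at most
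\[
5N(1+\log_4n)+2\log_2|S| .
\]
We have $T=O(\eta^{-1}\log(d\Delta))=O(d^3\log(dW))$ and $|H^+|\le n+2n^2(T+1)$. Since $d\le n$, inequality~\eqref{eq:faces} gives $\log|S|=O(d\log n+d\log\log W)$, and the bound follows.

\begin{proof}[Proof of Claim~\ref{claim:settle}]\renewcommand{\qedsymbol}{$\diamond$}
Let $y$ lie in the localization set at the end of the round. The forms of $R$ have the same signs at $x$ and $y$, the list is sorted at both points, and all searches have the same outcomes. Let $J:=\{j:c_{hj}b_j(x)\ne0\}$. Terms outside $J$ vanish at both points, so if $J=\emptyset$ then $h(x)=h(y)=0$.

Otherwise $\mu:=m_B(h,x)>0$. Let $b_k$ be the last form in the list whose index is in $J$. Multiply $y$ by a positive number so that $b_k(y)=b_k(x)$. We show that
\begin{equation}\label{eq:term}
|c_{hj}|\,|b_j(y)-b_j(x)|\le\frac{\mu}{4d}\qquad\text{for all }j\in J.
\end{equation}

Suppose first that every consecutive pair from $b_j$ to $b_k$ has an outcome $t<T$. The ratio of the absolute values of such a pair lies in $[\theta_t,\theta_{t+1})$ at both points. Therefore
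\[
(1+\eta)^{-N}\le \frac{b_j(y)}{b_j(x)}\le(1+\eta)^N .
\]
This quotient differs from $1$ by at most $2N\eta\le1/(4d)$, which proves~\eqref{eq:term}.

Suppose next that one of these pairs has outcome $T$. Then $b_j(x)$ and $b_j(y)$ have the same sign and absolute value at most $|b_k(x)|/(4d\Delta)$. By Cramer's rule, $c_{hj}/c_{hk}$ is a quotient of two nonzero integer determinants of absolute value at most $d!\,W^d\le\Delta$. So $|c_{hj}|\le\Delta|c_{hk}|$, and the left side of~\eqref{eq:term} is at most $|c_{hk}b_k(x)|/(4d)\le\mu/(4d)$.

Summing~\eqref{eq:term} gives $|h(y)-h(x)|\le\mu/4$, whereas $|h(x)|\ge\mu/2$. Hence $h(x)$ and $h(y)$ have the same sign.
\end{proof}

Theorem~\ref{thm:integer} is proved.
\end{proof}

\begin{remark}\label{rem:optimal}
The forms with coefficient vectors $(1,t,\dots,t^{d-1})$, $t=1,\dots,n$, are in general position. They cut $\R^d$ into $2\sum_{i<d}\binom{n-1}{i}\ge(n/d)^{d-1}$ open cells, so every tree for them has depth $\Omega(d\log(n/d))$. Here $\log\log W=O(\log n)$. Thus Theorem~\ref{thm:integer} is tight for $n\ge d^{1+\epsilon}$, for any fixed $\epsilon>0$.
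\end{remark}

\subsection*{Tight bounds for $k$-SUM, knapsack and sorting $X+Y$}

In sorting $X+Y$, one is given reals $x_1,\dots,x_m,y_1,\dots,y_m$ and must order the $m^2$ sums $x_i+y_j$.

\begin{corollary}[Combinatorial bounds]\label{cor:classical}
The least depth of a linear decision tree is
\begin{itemize}
\item[(i)] $\Theta(m\log m)$ for $k$-SUM, for each fixed $k\ge2$;
\item[(ii)] $\Theta(m^2)$ for knapsack;
\item[(iii)] $\Theta(m\log m)$ for sorting $X+Y$.
\end{itemize}
The upper bounds in (i) and (iii) hold with queries that involve at most $2k$ and $8$ variables, respectively.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:integer} to forms with coefficients in $\{-1,0,1\}$. For (i), take the at most $m^k$ sums of $k$ variables. For (ii), take the $2^m$ forms $\sum_{i\in I}x_i-x_0$, with $x_0=1$. For (iii), take the at most $m^4$ nonzero forms $x_i+y_j-x_k-y_l$. Each query combines at most two forms, each of which is one of these or a coordinate.

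The lower bounds are classical. The one in (ii) is the theorem of Dobkin and Lipton~\cite{DL78}, and in (iii) there are at least $m!$ outputs. We recall the argument for (i). Let $q:=\lfloor(m-k+2)/2\rfloor$. For each permutation $\pi$ of $\{1,\dots,q\}$, take the input
\[
\big(\pi(1),\dots,\pi(q),\,-\tfrac32,-\tfrac52,\dots,-q-\tfrac12,\,0,\dots,0\big)
\]
and perturb it slightly so that no sum of $k$ entries vanishes. For two different permutations, some sum of $k$ entries has opposite signs, so it vanishes on the segment between the two inputs. Localization sets are convex, so these $q!$ inputs reach different leaves.
\end{proof}

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
 & \bf Earlier bound & \bf This paper & \bf Lower bound\\[3pt]
Integer forms & $O(d\log(dW)\log n)$ & $O(d\log(n\log W))$ & $\Omega(d\log\frac nd)$\\[2pt]
$k$-SUM, $X+Y$ & $O(m\log^2m)$ & $O(m\log m)$ & $\Omega(m\log m)$\\[2pt]
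Knapsack & $O(m^2\log m)$ & $O(m^2)$ & $\Omega(m^2)$\\[2pt]
Real forms & $O(d\log^2d\log n)$ & $O(d\log d\log\frac{2n}d)$ & $\Omega(d\log\frac nd)$
\end{tabular}
\caption{Depth of linear decision trees. The first three earlier bounds are from~\cite{KLM}. The fourth is from~\cite{HKLM} and is randomized with bounded error. All new bounds are deterministic.}\label{tab:bounds}
\end{table}

\section{Bounds on the size of test sets}\label{sec:test}

In this section the coefficients are arbitrary reals. We first show that adapted bases exist, by the maximum determinant argument behind Auerbach's lemma.

\begin{lemma}\label{lem:adapted}
For every finite spanning set $R$ of forms and every $x$, some basis $B\subseteq R$ is adapted at $x$ to all of $R$.
\end{lemma}

\begin{proof}
For $\epsilon>0$, choose a basis $B\subseteq R$ maximizing $|\det B|/\prod_{b\in B}(|b(x)|+\epsilon)$. Replacing $b_j$ by $r\in R$ multiplies $|\det B|$ by $|c_{rj}|$, so $|c_{rj}|(|b_j(x)|+\epsilon)\le|r(x)|+\epsilon$. One basis is chosen for a sequence of values of $\epsilon$ tending to $0$. It satisfies $m_B(r,x)\le|r(x)|$ for all $r\in R$.
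\end{proof}

\begin{theorem}[Test set bound]\label{thm:test}
There is an absolute constant $C$ such that every $U\subseteq H$ has a test set of size at most $Cd$.
\end{theorem}

The proof is by random sampling, as in the work of Clarkson~\cite{Clarkson} and Haussler and Welzl~\cite{HW}. Being adapted is a conjunction of $d$ conditions, and counting their sign vectors directly would only give size $O(d\log d)$. The next lemma avoids this loss. Its first step is the known count of the cells of a tropical hyperplane arrangement~\cite{DS}.

\begin{lemma}\label{lem:traces}
Fix a basis $B$ and nonzero forms $h_1,\dots,h_M$, where $M\ge d$. As $x$ ranges over $\R^d$, the set of indices $i$ such that $B$ is not adapted to $h_i$ at $x$ takes at most $(8M/d)^{2d}$ values.
\end{lemma}

\begin{proof}
Write $h_i=\sum_jc_{ij}b_j$ and $\alpha_{ij}:=|c_{ij}|$. Say that a map $\psi:\{1,\dots,M\}\to\{1,\dots,d\}$ \emph{fits} $v\in\R^d_{\ge0}$ if $\alpha_{i\psi(i)}v_{\psi(i)}=\max_j\alpha_{ij}v_j$ for all $i$. Call $v$ generic if it is positive and exactly one map fits it. Let $\Psi$ be the set of maps that fit some generic vector. Generic vectors are dense and fitting is a closed condition, so every $v\ge0$ is fitted by a member of $\Psi$.

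A map $\psi\in\Psi$ is determined by the sizes $|\psi^{-1}(j)|$. Indeed, suppose that $\psi\ne\psi'$ have the same sizes and fit the generic vectors $v$ and $v'$, respectively. Then
\[
\prod_i\alpha_{i\psi(i)}v_{\psi(i)}>\prod_i\alpha_{i\psi'(i)}v_{\psi'(i)} .
\]
The entries of $v$ cancel, leaving $\prod_i\alpha_{i\psi(i)}>\prod_i\alpha_{i\psi'(i)}$. Using $v'$ gives the reverse inequality, a contradiction. Hence $|\Psi|\le\binom{M+d}{d}\le(2eM/d)^d$.

Given $x$, choose $\psi\in\Psi$ that fits $(|b_j(x)|)_j$. The set in the statement is determined by the signs at $x$ of the $2M$ forms $c_{i\psi(i)}b_{\psi(i)}\pm2h_i$. By~\eqref{eq:faces}, there are at most $(4eM/d)^d$ possibilities for each $\psi$. The lemma follows because $8e^2<64$.
\end{proof}

We also need the $\epsilon$-net theorem in the following form.

\begin{theorem}[\cite{HW,BEHW}]\label{thm:net}
Let $\mathcal V$ be a family of subsets of a finite probability space, and let $M\ge8/\epsilon$. Suppose that $\mathcal V$ has at most $\Pi$ distinct intersections with any set of at most $2M$ points. Then the probability that $M$ independent samples all miss some member of $\mathcal V$ of measure greater than $\epsilon$ is at most $2\Pi\,2^{-\epsilon M/2}$.
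\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
We may assume $U\ne\emptyset$. Let $a\ge32$ be an integer. Form a list of $(a+1)d$ independent uniform samples from $U$, followed by the $d$ coordinate forms. Let $R$ be the set of listed forms.

Fix $d$ positions of the list and condition on the forms in these positions. Suppose that they form a basis $B$. Let $V_x$ be the set of members of $U$ to which $B$ is not adapted at $x$. At least $ad$ samples lie outside the fixed positions, and they are still independent and uniform. By Lemma~\ref{lem:traces} and Theorem~\ref{thm:net}, the probability that $R$ misses some $V_x$ with $|V_x|>|U|/4$ is at most $2(16a)^{2d}2^{-ad/8}$.

There are at most $(e(a+2))^d$ choices of positions. So $R$ fails to be a test set with probability at most
\[
2\Big(e(a+2)(16a)^2\,2^{-a/8}\Big)^d .
\]
For a sufficiently large constant $a$ this is less than $1$, and we take $C:=a+2$.
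\end{proof}

\section{Arbitrary real coefficients}\label{sec:real}

One would like to remove the dependence on $W$ from Theorem~\ref{thm:integer} altogether.

\begin{conjecture}\label{conj:real}
For every $H$, problem~\eqref{eq:problem} has a linear decision tree of depth $O(d\log n)$.
\end{conjecture}

We do not prove this. For real data the quotients $c_{hj}/c_{hk}$ can occupy exponentially many scales as $B$ varies, and our construction of $H^+$ becomes too large. We come within a factor $\log d$ of the conjecture.

\begin{theorem}[Real point location bound]\label{thm:real}
For every $H$ and every $U\subseteq H$, there is a tree of depth $O(d\log d)$ that settles at least half of $U$ at each leaf. Consequently, problem~\eqref{eq:problem} has a tree of depth $O(d\log d\,\log(2n/d))$.
\end{theorem}

The proof has two parts. Lemma~\ref{lem:findbasis} finds an adapted basis in a test set, and Lemma~\ref{lem:usebasis} uses it to settle most forms to which it is adapted. Both rely on two subroutines.

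\begin{itemize}
\item \emph{Bisection.} Let $q_1,\dots,q_k$ be forms that are nonnegative at $x$. Split them into two halves, compare the two sums at $x$, and continue with the larger. After $\lceil\log_2k\rceil$ queries we have an index $i$ with $q_i(x)\ge\frac1{2k}\sum_jq_j(x)$.
\item \emph{Measuring.} Let $q(x),q'(x)>0$, and suppose that $q(x)/q'(x)$ is known to lie in $[\lambda,\lambda']$ with $\log(\lambda'/\lambda)\le d^{O(1)}$. Binary search among the numbers $\lambda(1+\eta)^t$ determines this ratio within a factor $1+\eta$, using $O(\log d)$ queries.
\end{itemize}

Testing groups of forms and measuring ratios are also ingredients of~\cite{HKLM}, where the tests use random combinations. We only test forms whose signs are known. Their sums cannot cancel, so no randomness is needed.

\subsection{Finding an adapted basis}

\begin{lemma}\label{lem:findbasis}
Let $R$ be a spanning set of at most $N$ forms. With $O(d\log d)$ queries one can find a basis $B\subseteq R$ that is adapted at $x$ to all of $R$.
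\end{lemma}

\begin{proof}
Query all of $R$, and choose a maximal independent set $B_0$ among the members that vanish at $x$. Restrict the nonvanishing members to the common kernel of $B_0$, which contains $x$. An adapted basis for these restrictions, together with $B_0$, is adapted to all of $R$. The procedure below works equally in a smaller dimension. So, after changing signs, we may assume that $r(x)>0$ for all $r\in R$. Write $\hat r:=r/r(x)$.

\emph{Step 1: a rough basis.} While more than $d$ forms remain, take a nontrivial dependency $\sum_r\gamma_rr=0$ among them. Apply bisection to the forms $|\gamma_r|r$, and discard the form $s$ that it selects. We have
\[
\hat s=-\sum_{r\ne s}\frac{\gamma_r\,r(x)}{\gamma_s\,s(x)}\,\hat r ,
\]
and the absolute values of these coefficients add up to at most $2N$. After $O(N\log N)$ queries, a basis $B'=\{b_1,\dots,b_d\}$ remains. For each $r\in R$, the coordinates of $\hat r$ in the basis $\hat b_1,\dots,\hat b_d$ satisfy
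\[
M_{rj}:=c_{rj}\frac{b_j(x)}{r(x)},\qquad |M_{rj}|\le\Lambda:=(2N)^N .
\]

\emph{Step 2: learning the entries that matter.} Put $\tau:=1/(10\,d!\,\Lambda^d)$. We maintain a partition of $R$ into classes, initially singletons. For each $r\in R$ in turn, let $J$ be the set of $j$ such that $b_j$ is outside the class of $r$, and ask whether
\[
\sum_{j\in J}|c_{rj}|\,b_j(x)>\tau\,r(x).
\]
If not, pass to the next $r$. If so, bisection finds $j\in J$ with $\tau/(2d)\le|M_{rj}|\le\Lambda$. Measure $b_j(x)/r(x)$, merge the classes of $b_j$ and $r$, and repeat the question with the new $J$.

There are fewer than $N$ merges, and $\log(2d\Lambda/\tau)\le d^{O(1)}$. So this step takes $O(d\log d)$ queries. At its end, $|M_{rj}|\le\tau$ whenever $r$ and $b_j$ lie in different classes.

\emph{Step 3: choosing the basis.} Let $M^0$ be $M$ with all entries between different classes replaced by $0$. Each $d\times d$ minor of $M^0$ differs from that of $M$ by at most $d!\,\tau\Lambda^{d-1}\le0.1$.

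The measured pairs form a spanning tree of each class. Fix a root $\rho$ in each class. Multiplying estimates along the tree gives, for each member $r$, a known number $v_r=\delta_r\,r(x)/\rho(x)$, where $(1+\eta)^{-N}\le\delta_r\le(1+\eta)^N$. Define $\widetilde M_{rj}:=c_{rj}v_{b_j}/v_r$ if $r$ and $b_j$ lie in the same class, and $\widetilde M_{rj}:=0$ otherwise. This matrix is known, and $\widetilde M_{rj}=M^0_{rj}\delta_{b_j}/\delta_r$. Its $d\times d$ minors therefore agree with those of $M^0$ within a factor $(1+\eta)^{2dN}\le1.1$.

Choose $d$ rows $B\subseteq R$ maximizing $|\det\widetilde M_B|$. Let $D$ be the largest absolute value of a $d\times d$ minor of $M$. The rows in $B'$ form the identity matrix, so $D\ge1$. Then
\[
|\det M_B|\ge\frac{D-0.1}{1.1^2}-0.1\ge\frac D2 .
\]
Thus $B$ is a basis. By Cramer's rule, the coordinates of every $\hat r$ in the basis $\{\hat b:b\in B\}$ have absolute value at most $2$. This says that $B$ is adapted to $r$ at $x$.
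\end{proof}

\subsection{Settling forms with max-times centerpoints}

Coefficient vectors may have zero entries, so the centerpoint may have to be taken in a coordinate subspace. The variational proof below is the one used for power diagrams with prescribed masses~\cite{AHA}.

\begin{lemma}\label{lem:centerpoint}
Let $(\alpha_h)_{h\in V}$ be a nonempty finite family of nonzero vectors in $\R^I_{\ge0}$, where $|I|\le d$. There are a nonempty set $J\subseteq I$ and a positive vector $p\in\R^J$ such that, for every $k\in J$, the sector
\[
Z_k:=\Big\{h\in V:\ \supp\alpha_h\subseteq J,\ \ \alpha_{hk}p_k=\max_{j\in J}\alpha_{hj}p_j\Big\}
\]
has at least $|V|/d$ members.
\end{lemma}

\begin{proof}
For $J\subseteq I$, let $V_J:=\{h\in V:\supp\alpha_h\subseteq J\}$. Choose an inclusion-minimal nonempty $J$ with $|V_J|\ge|J||V|/d$; the set $I$ satisfies this inequality. By minimality there is $\gamma>0$ such that
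\[
\frac{|J'|}{|J|}-\frac{|V_{J'}|}{|V_J|}\ge\gamma\qquad\text{for all }\emptyset\ne J'\subsetneq J .
\]
For $u\in\R^J$, define
\[
F(u):=\frac1{|V_J|}\sum_{h\in V_J}\ \max_{j\in\supp\alpha_h}(\ln\alpha_{hj}+u_j)-\frac1{|J|}\sum_{j\in J}u_j .
\]
Adding a constant to all $u_j$ does not change $F$, so assume $\min_ju_j=0$. Put $J_t:=\{j:u_j\le t\}$. Omitting the terms $\ln\alpha_{hj}$ changes $F$ by a bounded amount and leaves
\[
\int_0^{\max_ju_j}\Big(\frac{|J_t|}{|J|}-\frac{|V_{J_t}|}{|V_J|}\Big)\,dt\ \ge\ \gamma\max_ju_j .
\]
Hence $F$ has a minimizer $u$. Put $p_j:=e^{u_j}$. The right derivative of $F$ at $u$ in coordinate $k$ is $|Z_k|/|V_J|-1/|J|$, and it is nonnegative. So $|Z_k|\ge|V_J|/|J|\ge|V|/d$.
\end{proof}

\begin{lemma}\label{lem:usebasis}
Let $B$ be a basis and $U$ a finite set of forms. With $O(d\log d)$ queries one can settle all members of $U$ to which $B$ is adapted at $x$, with at most $e^{-2}|U|$ exceptions.
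\end{lemma}

\begin{proof}
Query $B$, and change signs so that $b_j(x)\ge0$ for all $j$. Let $I:=\{j:b_j(x)>0\}$ and $\alpha_h:=(|c_{hj}|)_{j\in I}$. Forms with $\alpha_h=0$ are already settled. Let $V$ consist of the other members of $U$. We maintain a partition of $I$ into classes, initially singletons. Repeat the following $2d$ times, or until $V$ is empty.

\begin{enumerate}
\item Apply Lemma~\ref{lem:centerpoint} to $V$, and put $a_j:=b_j/p_j$ for $j\in J$. By bisection, find $k\in J$ with $a_k(x)\ge\frac1{2d}\sum_{j\in J}a_j(x)$.
\item Let $A$ be the current class of $k$, and ask whether
\begin{equation}\label{eq:tail}
\sum_{j\in J\setminus A}a_j(x)\le\tfrac18a_k(x).
\end{equation}
If not, bisection finds $j\in J\setminus A$ with $1/(16d)\le a_j(x)/a_k(x)\le2d$. Measure this ratio, merge the classes of $j$ and $k$, and repeat this step.
\item Delete $Z_k$ from $V$.
\end{enumerate}

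There are fewer than $d$ merges in total, so we use $O(d\log d)$ queries. Whichever index $k$ the answers select, the centerpoint property removes a $1/d$ fraction of $V$. At most $e^{-2}|U|$ forms remain at the end.

Let $h$ be a form deleted in Step~3, and suppose that $B$ is adapted to $h$ at $x$. Put $\mu:=m_B(h,x)>0$. Let $y$ be any point of the localization set at that time, scaled so that $b_k(y)=b_k(x)$. Inequality~\eqref{eq:tail} holds at both points. Since $h\in Z_k$, for $z\in\{x,y\}$ we get
\[
\sum_{j\in J\setminus A}\alpha_{hj}b_j(z)
\le\alpha_{hk}p_k\sum_{j\in J\setminus A}a_j(z)
\le\tfrac18\alpha_{hk}b_k(x)\le\frac\mu8 .
\]
Every $j\in A$ is joined to $k$ by fewer than $d$ measured ratios, so $|b_j(y)/b_j(x)-1|\le2d\eta$. The terms of $h$ with $j\notin J$ vanish at both points. Therefore
\[
|h(y)-h(x)|\le\frac\mu4+2d^2\eta\mu<\frac\mu2\le|h(x)| ,
\]
and $h$ is settled.
\end{proof}

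\begin{proof}[Proof of Theorem~\ref{thm:real}]
Take a test set for $U$ from Theorem~\ref{thm:test}, and find a basis by Lemma~\ref{lem:findbasis}. It is adapted at $x$ to at least three quarters of $U$. After applying Lemma~\ref{lem:usebasis}, at most $(\frac14+e^{-2})|U|\le|U|/2$ forms are unsettled. For the second statement, start with $U=H$, repeat this on the unsettled forms until at most $d$ remain, and query those directly.
\end{proof}

\subsection{A lower bound for a single round}

The first bound in Theorem~\ref{thm:real} is best possible, even for coefficients $\pm1$. In particular, Theorem~\ref{thm:integer} cannot be proved by bounding the cost of every round by $O(d)$.

\begin{theorem}[Halving bound]\label{thm:halving}
Let $H$ consist of all forms with coefficient vector in $\{-1,1\}^d$. A tree that settles at least half of $H$ at each leaf has depth $\Omega(d\log d)$.
\end{theorem}

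\begin{proof}
Let $\xi$ be uniform on $\{-1,1\}^d$, let $g$ be a standard Gaussian vector, and let $\mathbb B$ be the Euclidean unit ball. We use two classical inequalities. The first is Talagrand's~\cite{Talagrand}: for nonempty $A\subseteq\{-1,1\}^d$,
\[
\E\exp\big(\dist(\xi,\conv A)^2/16\big)\le2^d/|A| .
\]
The second is Urysohn's~\cite{Schneider}: a convex body $K$ with support function $\sigma_K$ satisfies
\[
(\vol K/\vol\mathbb B)^{1/d}\le\E\sigma_K(g)/\E\|g\|_2 .
\]

Consider a leaf whose localization set $E$ has nonempty interior, and let $K$ be the closure of $E\cap\mathbb B$. Settled forms come in opposite pairs. So the set $A$ of coefficient vectors of forms in $H$ that are negative on $E$ has $|A|\ge2^d/4$. The function $\sigma_K$ is $1$-Lipschitz and vanishes on $\conv A$. By the inequalities of Talagrand and Jensen, $\E\sigma_K(\xi)\le4\sqrt{\ln4}<5$.

The function $t\mapsto\E\sigma_K(t_1\xi_1,\dots,t_d\xi_d)$ is convex and even in each $t_i$, hence nondecreasing in each $|t_i|$. Conditioning on the numbers $|g_i|$ gives
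\[
\E\sigma_K(g)\le5\,\E\|g\|_\infty=O(\sqrt{\log d}) .
\]
By Urysohn's inequality, $\vol K/\vol\mathbb B\le\big(O(\log d)/d\big)^{d/2}$. These sets $K$ cover $\mathbb B$ up to a null set. So the tree has $d^{\Omega(d)}$ leaves, while each node has at most three children.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{AHA} F.~Aurenhammer, F.~Hoffmann, and B.~Aronov. Minkowski-type theorems and least-squares clustering. \emph{Algorithmica} 20, 1998.

\bibitem{BO} A.~Basu and T.~Oertel. Centerpoints: A link between optimization and convex geometry. \emph{SIAM J. Optim.} 27, 2017.

\bibitem{BEHW} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~K. Warmuth. Learnability and the Vapnik--Chervonenkis dimension. \emph{J. ACM} 36, 1989.

\bibitem{Clarkson} K.~L. Clarkson. New applications of random sampling in computational geometry. \emph{Discrete Comput. Geom.} 2, 1987.

\bibitem{DS} M.~Develin and B.~Sturmfels. Tropical convexity. \emph{Doc. Math.} 9, 2004.

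\bibitem{DL76} D.~Dobkin and R.~J. Lipton. Multidimensional searching problems. \emph{SIAM J. Comput.} 5, 1976.

\bibitem{DL78} D.~Dobkin and R.~J. Lipton. A lower bound of $\frac12n^2$ on linear search programs for the knapsack problem. \emph{J. Comput. System Sci.} 16, 1978.

\bibitem{ES} E.~Ezra and M.~Sharir. A nearly quadratic bound for point-location in hyperplane arrangements, in the linear decision tree model. \emph{Discrete Comput. Geom.} 61, 2019.

\bibitem{Fredman} M.~L. Fredman. How good is the information theory bound in sorting? \emph{Theoret. Comput. Sci.} 1, 1976.

\bibitem{GM} S.~Gaubert and F.~Meunier. Carath\'eodory, Helly and the others in the max-plus world. \emph{Discrete Comput. Geom.} 43, 2010.

\bibitem{GP} A.~Gr{\o}nlund and S.~Pettie. Threesomes, degenerates, and love triangles. \emph{J. ACM} 65, 2018.

\bibitem{HW} D.~Haussler and E.~Welzl. $\epsilon$-nets and simplex range queries. \emph{Discrete Comput. Geom.} 2, 1987.

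\bibitem{HKLM} M.~Hopkins, D.~M. Kane, S.~Lovett, and G.~Mahajan. Point location and active learning: Learning partitions almost optimally. In \emph{Proc. FOCS}, 2020.

\bibitem{KLMgen} D.~M. Kane, S.~Lovett, and S.~Moran. Generalized comparison trees for point-location problems. In \emph{Proc. ICALP}, 2018.

\bibitem{KLM} D.~M. Kane, S.~Lovett, and S.~Moran. Near-optimal linear decision trees for $k$-SUM and related problems. \emph{J. ACM} 66, 2019.

\bibitem{Meiser} S.~Meiser. Point location in arrangements of hyperplanes. \emph{Inform. and Comput.} 106, 1993.

\bibitem{MadH} F.~Meyer auf der Heide. A polynomial linear search algorithm for the $n$-dimensional knapsack problem. \emph{J. ACM} 31, 1984.

\bibitem{Schneider} R.~Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}. Second edition, Cambridge University Press, 2014.

\bibitem{Talagrand} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81, 1995.

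\end{thebibliography}
\end{document}
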